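\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\providecommand{\abs}[1]{\lvert #1 \rvert}
\providecommand{\norm}[1]{\lVert #1 \rVert}
\providecommand{\set}[1]{\left\{ #1 \right\}}
\providecommand{\jap}[1]{\langle #1 \rangle}
\def\eps{\varepsilon}
\def\CC{\mathcal{C}}
\def\O{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{{\sc Definition}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\sc Remark}}

\begin{document}

\title[controllability in unbounded domains]{On the controllability of the heat
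and Schr\"odinger equations in unbounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miller showed that heat kernels centered far from the control region obstruct
null-controllability, and asked for a ``controlling capacity'' giving a necessary
and sufficient condition. We prove two converse results.
The first concerns an arbitrary open subset of the plane and an arbitrary measurable
control region. A capacity defined from the Dirichlet heat kernel is positive if and
only if the heat equation is approximately null-controllable at a cost uniform in the
data. An example shows that positive solutions cannot detect exact
null-controllability in this generality.
The second concerns $\R^{n}$ and products of intervals and circles, in any dimension.
A union of balls of fixed radius which comes within bounded distance of every point
null-controls $\partial_{t}\phi=z\Delta\phi$ in any time $T$ at cost $Ce^{C/T}$,
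uniformly for $\abs{z}=1$, $\re z\geq 0$. In particular it controls the
Schr\"odinger equation exactly, without periodicity or any condition on rays.
A measurable subset of $\R^{n}$ null-controls the heat equation if and only if it
null-controls the Schr\"odinger equation for data in some Sobolev space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

\subsection{The problem.}

Let $M$ be a non-empty open subset of $\R^{n}$, or a product of intervals and
circles. Let $\Delta$ be the Laplacian with form domain $H^{1}_{0}(M)$.
Given a time $T>0$ and a measurable control region $\Omega\subset M$, consider
\begin{gather}\label{eqz}
\partial_{t}\phi-z\Delta\phi={\bf 1}_{\Omega}u \ \text{ in }\ ]0,T[\times M,
\qquad \phi(0)=\phi_{0}\in L^{2}(M),
\end{gather}
where $u\in L^{2}(]0,T[\times M)$, $\abs{z}=1$ and $\re z\geq 0$.
This is the heat equation if $z=1$ and the Schr\"odinger equation if $z=i$.
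We write $\norm{\cdot}_{E}$ for the norm of $L^{2}(E)$, omitting $E$ when it is the
whole domain, and $\abs{E}$ for the measure of $E$.

Equation (\ref{eqz}) is {\em null-controllable} in time $T$ at cost $C$ if every
$\phi_{0}$ is steered to $\phi(T)=0$ by some $u$ with
$\norm{u}\leq C\norm{\phi_{0}}$. For $z=i$ this amounts to exact controllability.
It is {\em uniformly approximately null-controllable} in time $T$ if for each
$\alpha>0$ there is a $C$ such that every $\phi_{0}$ is steered to
$\norm{\phi(T)}\leq\alpha\norm{\phi_{0}}$ by some $u$ with
$\norm{u}\leq C\norm{\phi_{0}}$. Repeating such controls yields decay at any
prescribed exponential rate. By duality (cf.~\cite{DR77,TWX20}) and complex
conjugation, these properties are equivalent to
\begin{gather}\label{eqobs}
\forall f\in L^{2}(M),\quad
\norm{e^{zT\Delta}f}\leq C\norm{e^{zt\Delta}f}_{]0,T[\times\Omega}+\alpha\norm{f},
\end{gather}
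with $\alpha=0$ in the first case, and with any $\alpha>0$ and $C=C(\alpha)$ in the
second.

In \cite{Mil05}, Miller tested (\ref{eqobs}) on heat kernels. He obtained a
necessary condition for the null-controllability of the heat equation, which weighs
an averaged distance to $\Omega$ against the distance to $\partial M$. He also gave
controllable product domains, and suggested that some ``controlling capacity'' of
$\Omega$ should be decisive.

For $M=\R^{n}$, the answer was found in \cite{EV18,WWZZ19}. The heat equation is
null-controllable if and only if $\Omega$ is {\em thick}, i.e.\ there are
$\gamma,L>0$ such that $\abs{\Omega\cap Q}\geq\gamma\abs{Q}$ for all cubes $Q$ of
side $L$. This criterion extends to strips (cf.~\cite{Egi21}) and to manifolds with
bounded sectional curvature (cf.~\cite{DR24,DLR26}). We address two questions which
these results leave open.

The first is Miller's question for an arbitrary boundary, where thickness no longer
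measures the right thing. The second is whether the regions which control the heat
equation still control (\ref{eqz}) when the dissipation vanishes. For the
Schr\"odinger equation on $\R^{n}$, thickness is necessary, and it is sufficient if
$n=1$ (cf.~\cite{MPS21,HWW22,SSY25}). For $n\geq2$, the sufficient conditions known
to us require more structure: periodicity (cf.~\cite{Tau23,LBM23}, and
\cite{Jaf90,Kom92,AM14} for tori), or a condition along lines
(cf.~\cite{GJM22,GK26}).

\subsection{Elementary examples.}

We begin with two special cases whose statements involve only Euclidean distances.
Let $d_{\partial}$ denote the distance to $\R^{n}\setminus M$.

\begin{theorem}\label{th:sc}
Let $M\subset\R^{2}$ be a simply connected domain and let $T>0$. The heat equation
is uniformly approximately null-controllable in time $T$ if and only if for each
$\eps>0$ there are $\eps',L,m>0$ with the following property: whenever
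$d_{\partial}(y)\geq\eps$, the connected component of $y$ in
$\set{d_{\partial}>\eps'}\cap B(y,L)$ meets $\Omega$ in a set of measure at
least $m$.
\end{theorem}

In the next example there may be straight lines in $M$ which never meet $\Omega$.

\begin{theorem}\label{th:rod}
Let $M=S\times\R$ be an infinite rod with rectangular section $S$. Let
$\Omega\subset M$ be a union of balls of the same radius. The Schr\"odinger equation
is exactly controllable in any time $T>0$ if and only if $M\setminus\Omega$ does not
contain arbitrarily long pieces $S\times[t_{1},t_{2}]$. In that case the cost is at
most $Ce^{C/T}$.
\end{theorem}

\subsection{Main results.}

Let $K_{M}$ denote the Dirichlet heat kernel of $M$.

\begin{definition}\label{def:cap}
For measurable $E\subset M$ and $y\in M$, let
$$
w_{E}(y)=\int_{0}^{\infty}e^{-t}\int_{E}K_{M}(t,x,y)\,dx\,dt ,
$$
so that $(1-\Delta)w_{E}={\bf 1}_{E}$ in $M$ and $0\leq w_{E}\leq w_{M}\leq1$.
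The {\em controlling capacity} of $\Omega$ at level $\eps>0$ is
$$
\CC_{\eps}(\Omega)=\inf\set{w_{\Omega}(y)\;:\; y\in M,\ w_{M}(y)\geq\eps},
\qquad \inf\emptyset=+\infty .
$$
\end{definition}

In the first result, nothing is assumed about the regularity or the topology of $M$.

\begin{theorem}\label{th:cap}
Let $M\subset\R^{2}$ be open, let $\Omega\subset M$ be measurable and let $T>0$.
The following are equivalent.

i) $\CC_{\eps}(\Omega)>0$ for all $\eps>0$.

ii) For each $\eps>0$ there are $\eps',L,m>0$ such that, whenever
$w_{M}(y)\geq\eps$, the connected component $V_{y}$ of $y$ in
$\set{w_{M}>\eps'}\cap B(y,L)$ satisfies $\abs{\Omega\cap V_{y}}\geq m$.

iii) For each $\mu\geq0$ there is a $C$ such that
$\norm{f}\leq C(\norm{(\Delta+\mu)f}+\norm{f}_{\Omega})$ for all $f\in D(\Delta)$.

iv) The heat equation is uniformly approximately null-controllable in time $T$.
\end{theorem}

Th.\ref{th:cap} does not characterize exact null-controllability. The next statement
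shows that no test on heat kernels can do so for all open sets, whatever rates it
involves.

\begin{proposition}\label{prop:no}
There are a smooth (disconnected) open set $M\subset\R^{2}$ and an open set
$\Omega\subset M$ such that, for every $T>0$, inequality (\ref{eqobs}) with $z=1$
and $\alpha=0$ holds for all $f\geq0$, and yet the heat equation is not
null-controllable in time $T$.
\end{proposition}

The other two results concern exact null-controllability and hold in all dimensions.
Th.\ref{th:rod} is a particular case of the first.

\begin{theorem}\label{th:z}
Let $M$ be a product of $n$ factors, each of which is a circle or an open interval,
bounded or not. Let $\Omega\subset M$ be a non-empty union of Euclidean balls of
radius $\delta>0$. The following are equivalent.

i) $R=\sup_{y\in M}d(y,\Omega)$ is finite.

ii) Equation (\ref{eqz}) is null-controllable for some $z$ and some $T>0$.

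iii) Equation (\ref{eqz}) is null-controllable for all $z$ and all $T>0$, at cost
$Ce^{C/T}$ with $C$ independent of $z$ and $T$.

The constant $C$ depends only on $n$, $R$ and $\delta$.
\end{theorem}

\begin{theorem}\label{th:meas}
Let $\Omega\subset\R^{n}$ be measurable and let $T>0$. The following are equivalent.

i) $\Omega$ is thick, i.e.\ the heat equation on $\R^{n}$ is null-controllable.

ii) There is an $N$ such that, for the Schr\"odinger equation, every
$\phi_{0}\in H^{N}(\R^{n})$ is steered to $\phi(T)=0$ by some
$u\in L^{2}(]0,T[\times\Omega)$.
\end{theorem}

\begin{remark}
When $M$ is a torus and $z=i$, th.\ref{th:z} gives the controllability from any open
set, due to Jaffard \cite{Jaf90} and Komornik \cite{Kom92}, with the cost
$Ce^{C/T}$. The proof uses no information on lattice points. The order $1/T$ of the
exponent cannot be lowered (cf.~\cite{Mil04a,Mil04b}). We do not know whether one
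can take $N=0$ in th.\ref{th:meas} when $n\geq2$, nor whether th.\ref{th:cap} holds
when $n\geq3$.
\end{remark}

\begin{remark}
The proof of th.\ref{th:cap} must propagate smallness through a boundary which may
be present at all scales. We divide by a positive solution and use a stream function
and a quasiconformal map, as in \cite{Ale12,KSW15}. The idea of applying the maximum
principle to a weighted function in a perforated domain is taken from \cite{LMNN}.
Here the holes are imposed on us, and the weight is built from the integral which
underlies the classical $\cos\pi\rho$ theorem (cf.~\cite{Hay89}).

The proofs of th.\ref{th:z} and th.\ref{th:meas} apply the interpolation inequality
for the heat equation of \cite{WWZZ19} in every Galilean frame, after analytic
continuation in time, and then integrate over the frames.
\end{remark}

\section{The controlling capacity in the plane.}

In this section, we prove th.\ref{th:cap}, th.\ref{th:sc} and prop.\ref{prop:no}.
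Functions on $M$ are extended by zero, $B_{r}=B(0,r)$, and $\capa$ is the
logarithmic capacity. We use standard facts about equilibrium measures
(cf.~\cite{Ran95}). Brownian motion has generator $\Delta$.

\subsection{Order of vanishing in a perforated disk.}

\begin{lemma}\label{lem:order}
There is an absolute constant $\kappa\in]0,1/20[$ such that for each $A>0$ there is
an $\eta>0$ with the following property. Let $K\subset B_{2}$ be a non-empty compact
set with smooth boundary and connected complement, with $\capa K\leq\eta$ and
equilibrium measure $\nu$. Let $\mu\in[0,1]$ and $\alpha>0$. Let
$u\in H^{1}(B_{3/4})$ be real, vanish on $K$, solve $(\Delta+\mu)u=0$ in
$B_{3/4}\setminus K$, and satisfy $\norm{u}_{B_{3/4}}\leq2$ and
$\norm{u}_{B_{\kappa}}\geq\alpha$. If $p\in B_{\kappa}$ and
\begin{gather}\label{eqgood}
\int\abs{p-q}^{-1}d\nu(q)\leq A ,
\end{gather}
then $\norm{u}_{B(p,\rho)}\geq c\rho^{N}$ for all $\rho\leq1/2$, where $c,N>0$
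depend only on $\alpha$.
\end{lemma}

\begin{proof}
Unless otherwise stated, the constants in this proof are absolute.

{\em Step 1: a maximum principle.}
Let $\ell=-\log\capa K$ and $U(x)=-\int\log\abs{x-q}\,d\nu(q)$. The function
$\varphi_{0}=1-U/\ell$ is continuous, vanishes on $K$, and is positive and harmonic
off $K$. For $\eta\leq1/3$ it is at most $2$ on $B_{1}$. Let $\varphi$ solve
$(\Delta+\mu)\varphi=0$ in $B_{1}\setminus K$ with
$\varphi-\varphi_{0}\in H^{1}_{0}(B_{1}\setminus K)$. The first eigenvalue of
$B_{1}$ exceeds $5$, so the comparison principle gives
$\varphi_{0}\leq\varphi\leq2\cos(\sqrt{\mu}x_{1})/\cos1\leq4$. In particular,
\begin{gather}\label{eqZ}
1/2\leq\varphi\leq4\ \text{ in }B_{1}\setminus Z,\qquad
Z:=\set{U\geq\ell/2}\supset K .
\end{gather}

Let $X$ be $B_{3/4}$ minus the interior of $K$. By Hopf's lemma, $v=u/\varphi$ is
smooth on $X$. The field $b=\varphi\nabla u-u\nabla\varphi=\varphi^{2}\nabla v$
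vanishes on $\partial K$. Extended by zero, it is continuous and divergence free in
$B_{3/4}$. Let $\tilde{v}\in C^{1}(B_{3/4})$ satisfy
$\nabla\tilde{v}=(-b_{2},b_{1})$ and $\tilde{v}(p)=0$, and let $F=v+i\tilde{v}$ on
$X$. We claim that, for every open set $D\Subset B_{3/4}$,
\begin{gather}\label{eqMP}
F(D\cap X)\ \text{ is contained in the convex hull of }\ F(\partial D\cap X).
\end{gather}
Indeed, let $l=c_{1}v+c_{2}\tilde{v}+c_{3}$, with $c_{1}\neq0$, be negative on
$\partial D\cap X$. Testing $\operatorname{div}b=0$ with ${\bf 1}_{D}l_{+}$ and
using $b\cdot\nabla\tilde{v}=0$ gives $\nabla v=\nabla\tilde{v}=0$ on
$D\cap X\cap\set{l>0}$. Hence ${\bf 1}_{D}l_{+}$ is locally constant on $X$. It is
zero, because every component of $X$ reaches $\partial B_{3/4}$. Such functions $l$
suffice to separate a point from a compact convex set, which proves (\ref{eqMP}).

{\em Step 2: an upper bound.} We shall use the elementary inequality
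\begin{gather}\label{eqav}
\frac{1}{\rho}\int_{\rho}^{2\rho}\log\frac{1}{\abs{t-d}}\,dt
\leq C+\log\frac{1}{\max(d,\rho)},\qquad d\geq0,\ \rho>0 .
\end{gather}
Let $\rho\leq1/8$. Take $d=\abs{q-p}$ and integrate with respect to $\nu$. By
(\ref{eqgood}), $U\leq C+A$ on some circle with center $p$ and radius in
$]\rho,2\rho[$, and also $U(p)\leq A$. If $\eta$ is small, this circle and $p$ lie
outside $Z$. Then (\ref{eqZ}) and (\ref{eqMP}) give
$\abs{v}\leq2\sup_{B(p,2\rho)}\abs{u}$ on $B(p,\rho)\cap X$.

Since $\abs{u}$ and $\varphi$ are subsolutions across $K$, the mean value and
Caccioppoli inequalities give $\norm{\nabla\varphi}_{B(p,2\rho)}\leq C$ and
\begin{gather}\label{eqCac}
\sup_{B(p,2\rho)}\abs{u}+\norm{\nabla u}_{B(p,2\rho)}
\leq C\rho^{-1}\norm{u}_{B(p,4\rho)} .
\end{gather}
So $\norm{\nabla\tilde{v}}_{B(p,2\rho)}$ has the same bound. By the Cauchy--Schwarz
inequality, so has the oscillation of $\tilde{v}$ on some circle with center $p$ and
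radius in $]\rho,2\rho[$. With (\ref{eqMP}) and $\tilde{v}(p)=0$, we obtain
\begin{gather}\label{equp}
\sup_{B(p,\rho)\cap X}\abs{F}\leq C\rho^{-1}\norm{u}_{B(p,4\rho)},
\qquad\rho\leq1/8 .
\end{gather}

{\em Step 3: a change of variables.}
By (\ref{eqZ}), $\abs{\bar{\partial}F}\leq\frac{15}{17}\abs{\partial F}$ in
$B_{3/4}\setminus Z$. By the measurable Riemann mapping theorem (cf.~\cite{AIM09}),
there is a quasiconformal homeomorphism $H$ of $\C$, with $H(p)=0$ and $H(p+1)=1$,
whose Beltrami coefficient is $\bar{\partial}F/\partial F$ at the points of
$B_{3/4}\setminus Z$ where $\partial F\neq0$, and is zero elsewhere. Then
$G=F\circ H^{-1}$ is holomorphic in $H(B_{3/4}\setminus Z)$. The H\"older estimates
for normalized quasiconformal maps give $\beta\in]0,1]$ such that
\begin{gather}\label{eqH}
C^{-1}\abs{q-q'}^{1/\beta}\leq\abs{H(q)-H(q')}\leq C\abs{q-q'}^{\beta},
\qquad q,q'\in B_{2}.
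\end{gather}
Thus we can fix $R\leq1$, and then $\kappa$, so that
$\overline{B_{R}}\subset H(B(p,1/8))$ and $H(B(p,2\kappa))\subset B_{R/16}$.

{\em Step 4: a weight.}
Let $\lambda=\beta/4$. By (\ref{eqgood}) and (\ref{eqH}),
$\int\abs{H}^{-\lambda}d\nu\leq C_{0}A$. For $m>0$, let $\sigma$ be the image under
$H$ of the measure $m(C_{0}A)^{-1}\abs{H}^{-\lambda}\nu$. Its mass is at most $m$.
Let
$$
\psi(\zeta)=\int\log\abs{\zeta-\zeta'}\,d\sigma(\zeta'),\qquad
W(\zeta)=\psi(\zeta)-\log\abs{\zeta}.
$$
Since $\nu$ has a bounded density on $\partial K$ and $p\notin K$, the function
$\psi$ is continuous and $\int\abs{\zeta-\zeta'}^{-\lambda}d\sigma(\zeta')$ is
finite. There is a $C_{1}$ such that $\psi\leq C_{1}m$ on $\overline{B_{R}}$ and, by
(\ref{eqav}), $\psi\geq-C_{1}m$ on some circle $\abs{\zeta}=t_{1}$ with
$R/16<t_{1}<R/8$. We fix $m$ by $e^{2C_{1}m}=2$.

We claim that, if $\eta$ is small enough in terms of $A$, then
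\begin{gather}\label{eqwell}
\begin{split}
&\text{each }\zeta\in H(Z)\cap B_{R}\text{ is the center of a circle}\\
&\text{of radius less than }\abs{\zeta}/2\text{ on which }W>W(\zeta).
\end{split}
\end{gather}
On the circle of radius $t\abs{\zeta}/2$, $0<t<1$, we have
\begin{gather}\label{eqW}
W-W(\zeta)\geq
\int\log\Big|1-\frac{t\abs{\zeta}}{2\abs{\zeta-\zeta'}}\Big|\,d\sigma(\zeta')-t .
\end{gather}
For $d>0$, recall that
$\int_{0}^{\infty}\log\abs{1-t/d}\,t^{-1-\lambda}dt
=\frac{\pi}{\lambda}\cot(\pi\lambda)\,d^{-\lambda}$, which is positive as
$\lambda<1/2$. The part $t>1$ is at most $\lambda^{-1}\log(1+1/d)+\lambda^{-2}$, so
the part $t<1$ is at least $cd^{-\lambda}-C$. Hence the integral of the right hand
side of (\ref{eqW}) against $t^{-1-\lambda}dt$ on $]0,1[$ is at least $cJ-C$, where
$J=\int\abs{\zeta}^{\lambda}\abs{\zeta-\zeta'}^{-\lambda}d\sigma(\zeta')$. We use
$\abs{\zeta}^{\lambda}\geq\abs{\zeta'}^{\lambda}-\abs{\zeta-\zeta'}^{\lambda}$, and
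then (\ref{eqH}), Jensen's inequality and $U(H^{-1}(\zeta))\geq\ell/2$, to get
$$
J\geq\frac{m}{C_{0}A}\int\abs{\zeta-H(q)}^{-\lambda}d\nu(q)-m
\geq\frac{c}{A}\,\eta^{-\lambda\beta/2}-m .
$$
For small $\eta$, the right hand side of (\ref{eqW}) is therefore positive for some
$t$. This proves (\ref{eqwell}).

{\em Step 5: conclusion.}
By (\ref{eqMP}), at some point of $H(X)$ on the circle $\abs{\zeta}=t_{1}$ we have
$\abs{G}\geq\sup_{B_{\kappa}}\abs{u}/4\geq\alpha/4$. Let $\rho<R/32$ and $N>0$.
Among the points where $\abs{G}e^{NW}$ attains its maximum over the compact set
$H(X)\cap\set{\rho\leq\abs{\zeta}\leq R}$, choose a point $\zeta$ of largest
modulus. Assume that $2\rho<\abs{\zeta}<R/2$. If $\zeta\in H(Z)$, then (\ref{eqMP})
gives a larger value on the circle of (\ref{eqwell}). If $\zeta\notin H(Z)$, then
$\log\abs{G}+NW$ is subharmonic near $\zeta$, hence constant near $\zeta$. Both
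cases contradict the choice of $\zeta$.

So $\abs{\zeta}\leq2\rho$ or $\abs{\zeta}\geq R/2$. By (\ref{equp}),
$\abs{G}\leq C_{2}$ on $H(X)\cap\overline{B_{R}}$. The bounds on $\psi$ now give
$$
\frac{\alpha}{4}\leq\max\Big\{\Big(\frac{2t_{1}}{\rho}\Big)^{N}
\sup_{H(X)\cap\overline{B_{2\rho}}}\abs{G},\
\Big(\frac{4t_{1}}{R}\Big)^{N}C_{2}\Big\}.
$$
Since $4t_{1}/R\leq1/2$, the second term is less than $\alpha/4$ for some $N$
depending only on $\alpha$. Then the supremum is at least $\alpha\rho^{N}/4$. As
$H^{-1}(\overline{B_{2\rho}})\subset B(p,C\rho^{\beta})$, the lemma follows from
(\ref{equp}), with a larger $N$.
\end{proof}

\subsection{Propagation of smallness.}

\begin{lemma}\label{lem:local}
For each $\gamma>0$ there is an $\eta>0$, and then for each $\alpha>0$ there is a
$C$, with the following property. Let $M\subset\R^{2}$ be open, let $B=B(x,r)$
satisfy $\capa(\overline{B}\setminus M)\leq\eta r$, let $0\leq\mu r^{2}\leq1$, and
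let $E\subset B(x,\kappa r)$ satisfy $\abs{E}\geq\gamma r^{2}$. Then
$$
\forall f\in D(\Delta),\quad
\norm{f}_{B(x,\kappa r)}\leq\alpha\norm{f}_{B}
+C\left(\norm{f}_{E}+r^{2}\norm{(\Delta+\mu)f}_{B\cap M}\right).
$$
\end{lemma}

\begin{proof}
We may assume that $B=B_{1}$ and that $f$ is real. Let $A=4\pi/\gamma$ and let
$2\eta$ be the number given by lem.\ref{lem:order}.

We first approximate $f$ by functions to which that lemma applies. Let
$g=(\Delta+\mu)f$ and let $h\in H^{1}_{0}(B\cap M)$ solve $(\Delta+\mu)h=g$. Then
$\norm{h}\leq\norm{g}_{B\cap M}$, and $u=f-h$ solves $(\Delta+\mu)u=0$ in $B\cap M$.
A bounded component $P$ of the complement of $\overline{B}\setminus M$ is a
component of $M$ contained in $B$. So $u\in H^{1}_{0}(P)$, and $u=0$ on $P$. Let
$K_{0}$ be the union of $\overline{B}\setminus M$ with these components. It has the
same capacity and a connected complement.

The function $u$ is the limit in $H^{1}(B_{3/4})$ of functions
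$\psi_{j}\in C^{\infty}_{0}(B\setminus K_{0})$. Choose a non-empty compact set
$K_{j}\subset B_{2}$ containing $K_{0}$ and disjoint from $\supp\psi_{j}$, with
smooth boundary, connected complement and $\capa K_{j}\leq2\eta$. Let $u_{j}$ solve
$(\Delta+\mu)u_{j}=0$ in $B_{3/4}\setminus K_{j}$ with
$u_{j}-\psi_{j}\in H^{1}_{0}(B_{3/4}\setminus K_{j})$. Since $u$ solves the same
equation there, coercivity bounds $u_{j}-\psi_{j}$ by a multiple of $u-\psi_{j}$ in
$H^{1}(B_{3/4})$. Hence $u_{j}\to u$.

Now assume that the lemma fails for some $\alpha$. Normalizing $\norm{f}_{B}=1$ and
using this approximation, we obtain a sequence $(K_{k},\mu_{k},u_{k})$ as in
lem.\ref{lem:order}, with $\alpha/2$ in place of $\alpha$, and sets
$E_{k}\subset B_{\kappa}$ with $\abs{E_{k}}\geq\gamma$ and
$\norm{u_{k}}_{E_{k}}\to0$. Since $\int_{B_{1}}\abs{p-q}^{-1}dp\leq2\pi$, the set
$E_{k}'$ of points of $E_{k}$ satisfying (\ref{eqgood}) has measure at least
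$\gamma/2$. Along a subsequence, $u_{k}$ converges to some $u$ weakly in
$H^{1}(B_{2/3})$ and strongly in $L^{2}(B_{2/3})$, and ${\bf 1}_{E_{k}'}$ converges
weakly-$*$ in $L^{\infty}$ to some non-zero $a\geq0$. Then $u=0$ almost everywhere
on $\set{a>0}$.

Let $p$ be a point of density of $\set{a>0}$. It is a limit of points
$p_{k}\in E_{k}'$, so lem.\ref{lem:order} gives
$\norm{u}_{B(p,\rho)}\geq c\rho^{N}$. On the other hand, $u$ inherits the gradient
bound in (\ref{eqCac}). As in \cite{FG92}, the H\"older and Sobolev inequalities give
$$
\norm{u}_{B(p,\rho)}\leq
C\left(\rho^{-2}\abs{B(p,\rho)\cap\set{u\neq0}}\right)^{1/4}\norm{u}_{B(p,2\rho)} .
$$
The factor in parentheses tends to zero with $\rho$. So $u$ vanishes to infinite
order at $p$, which is a contradiction.
\end{proof}

The capacity hypothesis of lem.\ref{lem:local} holds at a uniform scale wherever
$w_{M}$ is not small.

\begin{lemma}\label{lem:clear}
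For all $\eps',\eta\in]0,1[$ there is an $r_{0}>0$, independent of $M$, such that
$w_{M}(x)\geq\eps'$ and $r\leq r_{0}$ imply
$\capa(\overline{B(x,r)}\setminus M)\leq\eta r$.
\end{lemma}

\begin{proof}
Let $r<1/4$ and assume that $K=\overline{B(x,r)}\setminus M$ has capacity greater
than $\eta r$. Let $\nu$ be its equilibrium measure. The function
$g=\int\log\abs{\cdot-q}\,d\nu(q)-\log\capa K$ is non-negative, and harmonic off
$K$. It satisfies $g(x)\leq\log(1/\eta)$, and $g\geq\log(r^{-1/2}-1)$ on
$\partial B(x,\sqrt{r})$. By optional stopping, the ratio of these two numbers
bounds the probability that Brownian motion from $x$ reaches this circle before
leaving $M$. The mean exit time from $B(x,\sqrt{r})$ is $r/4$. Therefore
$w_{M}(x)\leq r/4+\log(1/\eta)/\log(r^{-1/2}-1)$, which is less than $\eps'$ for
small $r$.
\end{proof}

\subsection{Proof of th.\ref{th:cap} and th.\ref{th:sc}.}

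{\em i) implies ii).}
Let $w_{M}(y)\geq\eps$ and $\delta=\CC_{\eps}(\Omega)$. Take $\eps'=\delta/4$, and
take $L$ so large that the exit time $\tau$ of Brownian motion from $B(y,L)$
satisfies $\mathbb{E}_{y}e^{-\tau}\leq\delta/4$. When this motion leaves $V_{y}$, it
either leaves $M$, or is at a point where $w_{\Omega}\leq w_{M}\leq\delta/4$, or
leaves $B(y,L)$. Let $\Gamma\in L^{2}(\R^{2})$ be the fundamental solution of
$1-\Delta$. The strong Markov property gives
$$
\delta\leq w_{\Omega}(y)\leq\int_{\Omega\cap V_{y}}\Gamma(x-y)\,dx+\delta/2
\leq\norm{\Gamma}\,\abs{\Omega\cap V_{y}}^{1/2}+\delta/2 .
$$

{\em ii) implies iii).}
Let $g=(\Delta+\mu)f$ and $\eps=1/(4+2\mu)$. Since $w_{M}>0$ and
$(1-\Delta)w_{M}=1$, the usual ground state substitution $f=w_{M}h$ gives
$\int_{M}\abs{f}^{2}/w_{M}\leq\norm{\nabla f}^{2}+\norm{f}^{2}$, first on
$C^{\infty}_{0}(M)$ and then on $H^{1}_{0}(M)$. Hence
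\begin{gather}\label{eqland}
\norm{f}^{2}_{\set{w_{M}<\eps}}\leq\tfrac{1}{2}\norm{f}^{2}+\norm{g}^{2}.
\end{gather}
Take $\eps',L,m$ from ii), let $\gamma=\kappa^{2}\min(1/2,m/(25L^{2}))$, and take
$\eta$ from lem.\ref{lem:local}. Fix $r\leq L$ with $\mu r^{2}\leq1$ and so small
that lem.\ref{lem:clear} applies.

Let $w_{M}(y)\geq\eps$. A maximal $\kappa r/2$-separated subset of $V_{y}$
containing $y$ has at most $N_{0}=(5L/(\kappa r))^{2}$ points. The open disks of
radius $\kappa r/2$ around them cover the connected set $V_{y}$. So there are points
$y=x_{0},\dots,x_{k}$ in $V_{y}$, with $k\leq N_{0}$, such that
$\abs{x_{j+1}-x_{j}}<\kappa r$ and
$\abs{\Omega\cap B(x_{k},\kappa r)}\geq m/N_{0}\geq\gamma r^{2}$.

Apply lem.\ref{lem:local} at $x_{j}$ with
$E=B(x_{j},\kappa r)\cap B(x_{j+1},\kappa r)$ for $j<k$, and at $x_{k}$ with
$E=\Omega\cap B(x_{k},\kappa r)$. At each step, choose the small parameter in terms
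of the constants of the preceding steps. For any $\alpha>0$, this gives a $C$
independent of $y$ such that
$$
\norm{f}_{B(y,\kappa r)}\leq\alpha\norm{f}_{B(y,2L)}
+C\left(\norm{f}_{\Omega\cap B(y,2L)}+\norm{g}_{B(y,2L)}\right).
$$
Square this and sum over a maximal $\kappa r$-separated subset of
$\set{w_{M}\geq\eps}$. The overlap of the disks $B(y,2L)$ is bounded independently
of $\alpha$. Taking $\alpha$ small and adding (\ref{eqland}) proves iii).

{\em iii) implies iv).}
If (\ref{eqobs}) fails for some $\alpha>0$, there are unit vectors $f_{k}$ with
$\norm{e^{T\Delta}f_{k}}\geq\alpha$ and
$\norm{e^{t\Delta}f_{k}}_{]0,T[\times\Omega}\to0$. Then
$\norm{\psi(-\Delta)f_{k}}_{\Omega}\to0$ whenever
$\psi(\lambda)=\int_{0}^{T}\chi(t)e^{-t\lambda}dt$ with
$\chi\in C^{\infty}_{0}(]0,T[)$. By uniqueness for the Laplace transform, these
$\psi$ are dense among the continuous functions on $[0,\infty[$ vanishing at
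infinity, so the same limit holds for all the latter.

Along a subsequence, the spectral measures of $f_{k}$ for $-\Delta$ converge
vaguely. The limit is not zero, since $\norm{e^{T\Delta}f_{k}}\geq\alpha$. Let $\mu$
be in its support, let $C$ be given by iii), and let $\psi$ be supported within
$1/(2C)$ of $\mu$ with $\psi(\mu)=1$. Then
$\norm{\psi(-\Delta)f_{k}}\leq2C\norm{\psi(-\Delta)f_{k}}_{\Omega}\to0$, which
contradicts the choice of $\mu$.

{\em iv) implies i).}
This is the heat kernel test of \cite{Mil05}. Let $w_{M}(y)\geq\eps$,
$t_{0}=\eps/4$ and $k_{t}=K_{M}(t,\cdot,y)$. Since $\int k_{t}$ is non-increasing
and at most $1$, we have $\int k_{2t_{0}}\geq\eps/2$. Since $k_{t}$ is dominated by
the Gaussian kernel, it follows that $\norm{k_{2t_{0}}}\geq c(\eps)>0$, and also
$\norm{k_{t_{0}}}\leq C(\eps)$. As $\norm{k_{t}}$ is non-increasing and log-convex,
$\norm{k_{t_{0}+T}}\geq c(\eps,T)>0$. Moreover,
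$$
\int_{0}^{T}\norm{k_{t_{0}+t}}_{\Omega}^{2}\,dt
\leq(4\pi t_{0})^{-1}e^{t_{0}+T}w_{\Omega}(y).
$$
Thus (\ref{eqobs}) with $f=k_{t_{0}}$ and a small $\alpha$ bounds $w_{\Omega}(y)$
from below, independently of $y$. This completes the proof of th.\ref{th:cap}.

Th.\ref{th:sc} follows once we know that $w_{M}$ is bounded away from zero on a set
exactly when $d_{\partial}$ is. Comparison with a disk gives one direction. For the
other, let $M$ be simply connected and $d_{\partial}(x)\leq r/2$. Then
$\overline{B(x,r)}\setminus M$ contains a continuum of diameter at least $r/2$, so
its capacity is at least $r/8$, and lem.\ref{lem:clear} applies with $\eta=1/9$.

\subsection{Proof of prop.\ref{prop:no}.}

For $N\geq2$, place $2N$ unit disks symmetrically on a large circle and join them to
the origin by thin radial corridors. We obtain a smooth, bounded, simply connected
domain $S_{N}\ni0$ of inradius at most $2$. We take it symmetric about the lines
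$\arg x\in(\pi/N)\mathbb{Z}$, with one disk in each sector. Its first eigenvalue is
at least an absolute constant $c_{0}>0$ (cf.~\cite{Hay78}).

By odd reflections, a first eigenfunction of one sector extends to a normalized
eigenfunction $e_{N}$ of $S_{N}$. Its eigenvalue is at most $6$, and it vanishes to
order $N$ at the origin. So $\norm{e_{N}}^{2}_{B_{\rho}}\leq C_{N}\rho^{2N}$ for
small $\rho$. For $t\in[1,2]$, the heat kernel of $S_{N}$ is comparable to the
tensor square of the ground state (cf.~\cite{DS84}). Hence, for small $\rho$, all
$f\geq0$ on $S_{N}$ and all $\tau\geq2$,
$$
\norm{e^{\tau\Delta}f}^{2}\leq C_{N}\rho^{-2}e^{-2c_{0}\tau}
\int_{0}^{\tau}\norm{e^{t\Delta}f}_{B_{\rho}}^{2}\,dt .
$$
Let $\rho_{N}=\exp(-\eps_{N}^{-2}N^{-1/2})$, with $\eps_{N}\leq1/N$ so small that
these estimates apply and $C_{N}\eps_{N}^{-2}\leq1/\rho_{N}$. Let $M$ be a union of
translates of the sets $\eps_{N}S_{N}$ at mutual distances at least $1$, and let
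$\Omega$ be the union of the corresponding translates of $\eps_{N}B_{\rho_{N}}$.

Fix $T$, and consider on the $N$th component the ratio of $\norm{e^{T\Delta}f}^{2}$
to $\norm{e^{t\Delta}f}^{2}_{]0,T[\times\Omega}$. For $f\geq0$ and large $N$, it is
at most $\exp(\eps_{N}^{-2}(3N^{-1/2}-2c_{0}T))\leq1$. On the finitely many other
components it is bounded, by \cite{LR95}. But for the rescaled $e_{N}$ it is at
least $T^{-1}\exp(\eps_{N}^{-2}(N^{1/2}-12T))$, which tends to infinity.

\section{From the heat equation to the Schr\"odinger equation.}

In this section, we prove th.\ref{th:z} and th.\ref{th:meas}. We work on $\R^{n}$
until the last part of sect.\ref{sec:z}. By complex conjugation, we may assume that
$z=a+ib$ with $a,b\geq0$. Let $D=-i\nabla$ and let $\hat{f}$ be the unitary Fourier
transform of $f$. For a Schwartz function $f$ and $\xi\in\R^{n}$, let
$$
G_{\xi}(\tau)=e^{-\tau\abs{D-\xi}^{2}}f,\qquad\re\tau\geq0 .
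$$
This is the heat flow in the frame where the frequency $\xi$ is at rest.

\subsection{Heat estimates in a moving frame.}

We use Kovrijkine's form of the Logvinenko--Sereda theorem (cf.~\cite{Kov01}). If
$E$ is thick, there is a $C$, depending only on $n$ and the thickness parameters,
such that $\norm{h}\leq Ce^{Ck}\norm{h}_{E}$ whenever $\hat{h}$ is supported in a
ball of radius $k$, with any center.

\begin{lemma}\label{lem:frame}
Let $\omega$ be thick with parameters $(\gamma,L)$. There are $C>0$ and
$\theta\in]0,1[$, depending only on $n,\gamma,L$, such that for all $T\in]0,1]$,
$s\geq0$, and all $z$, $\xi$ and $f$,
\begin{gather*}
\norm{G_{\xi}(s+T)}^{2}\leq Ce^{C/T}A_{\xi}^{\theta}\,\norm{G_{\xi}(s)}^{2(1-\theta)},
\\ \text{where}\quad
A_{\xi}=\frac{1}{T}\int_{0}^{T}\!\!\int{\bf 1}_{\omega}(x+2bt\xi)\,
\abs{G_{\xi}(s+zt)(x)}^{2}\,dx\,dt .
\end{gather*}
\end{lemma}

\begin{proof}
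Let $I_{x}=\set{t\in[0,T]:x+2bt\xi\in\omega}$. The mean of $\abs{I_{x}}$ over any
cube of side $L$ is at least $\gamma T$. So
$E=\set{x:\abs{I_{x}}\geq\gamma T/2}$ is thick with parameters $(\gamma/2,L)$,
whatever $\xi$ is.

The square $\set{s+z(t-it'):0\leq t,t'\leq T}$ lies in $\set{\re\tau\geq s}$. Its
center $\tau_{*}$ satisfies $T/2\leq\re\tau_{*}-s\leq T$. Let $\varpi$ be its
harmonic measure at $\tau_{*}$. The density of $\varpi$ is at most $C/T$. For
$x\in E$, the subset $J_{x}=s+zI_{x}$ of the boundary has
$\varpi(J_{x})\geq2\theta$, where $\theta>0$ depends only on $\gamma$.

Let $g(\tau)=\abs{G_{\xi}(\tau)(x)}^{2}$. Since $\log g$ is subharmonic, Jensen's
inequality on $J_{x}$ and on its complement gives
$$
g(\tau_{*})\leq2\Big(\int_{J_{x}}g\,d\varpi\Big)^{2\theta}
\Big(\int g\,d\varpi\Big)^{1-2\theta},\qquad x\in E .
$$
Write $h=G_{\xi}(\tau_{*})$ and $h_{0}=G_{\xi}(s)$. We have
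$\norm{G_{\xi}(\tau)}\leq\norm{h_{0}}$ on the square. So integrating over $E$ and
using H\"older's inequality yields
\begin{gather}\label{eqtwo}
\norm{h}_{E}\leq CA_{\xi}^{\theta}\norm{h_{0}}^{1-2\theta}.
\end{gather}

The part of $h$ with frequencies outside $B(\xi,k)$ has norm at most
$e^{-Tk^{2}/2}\norm{h_{0}}$. Applying Kovrijkine's theorem to the other part gives,
for all $k\geq0$,
$$
\norm{h}\leq Ce^{Ck}\big(\norm{h}_{E}+e^{-Tk^{2}/2}\norm{h_{0}}\big)
\leq Ce^{C^{2}/T}\big(e^{Tk^{2}/4}\norm{h}_{E}+e^{-Tk^{2}/4}\norm{h_{0}}\big).
$$
Optimizing in $k$, we get $\norm{h}^{2}\leq Ce^{C/T}\norm{h}_{E}\norm{h_{0}}$. We
conclude with (\ref{eqtwo}) and $\norm{G_{\xi}(s+T)}\leq\norm{h}$.
\end{proof}

\subsection{Integration over the frames.}

Let $\Omega$ be a union of balls of radius $\delta$ with
$\sup_{y}d(y,\Omega)\leq R$. Let $\omega$ be the union of the concentric balls of
radius $\delta/2$. Then $\omega$ is thick, and its $\delta/2$-neighborhood is
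contained in $\Omega$. Let $\delta_{0}=\delta^{2}/512$. Constants now depend only on
$n$, $R$ and $\delta$. Note that the spectral assumption of the next lemma is void
for the Schr\"odinger equation, where $a=0$.

\begin{lemma}\label{lem:low}
There are $C_{*}>0$ and $T_{0}\in]0,1]$ such that, if $T\leq T_{0}$ and $\hat{f}$ is
supported in $\set{\eta:a\abs{\eta}^{2}\leq\delta_{0}/T^{2}}$, then
$$
\norm{f}^{2}\leq e^{C_{*}/T}\int_{0}^{T}\norm{e^{zt\Delta}f}_{\Omega}^{2}\,dt .
$$
\end{lemma}

\begin{proof}
By density, we may assume that $f$ is a Schwartz function of norm $1$. Let
$\phi(t)=e^{zt\Delta}f$ and
$\O=T^{-1}\int_{0}^{T}\norm{\phi(t)}_{\Omega}^{2}dt$. Let
$T\leq\min(1,\delta_{0})$ and $s=cT$, where $c\in]0,1]$ will be chosen last. Let
$\Xi$ be the $T^{-1/2}$-neighborhood of $\supp\hat{f}$. By Plancherel's theorem,
\begin{gather}\label{eqPl}
\int_{\Xi}\norm{G_{\xi}(s+T)}^{2}d\xi\geq e^{-4}\abs{B(0,1)}\,T^{-n/2},\qquad
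\int_{\R^{n}}\norm{G_{\xi}(s)}^{2}d\xi=\Big(\frac{\pi}{2s}\Big)^{n/2}.
\end{gather}

We now estimate $\int_{\Xi}A_{\xi}d\xi$. With $\xi'=(1+at/s)\xi$ and
$\beta=at(1+at/s)\abs{\xi}^{2}$, we have the identity
$$
-(s+zt)\abs{\eta-\xi}^{2}=-zt\abs{\eta}^{2}-s\abs{\eta-\xi'}^{2}
+2ibt\,\xi\cdot\eta+\beta-ibt\abs{\xi}^{2}.
$$
Therefore
\begin{gather}\label{eqGal}
\abs{G_{\xi}(s+zt)(x)}
=e^{\beta}\,\big|\big(e^{-s\abs{D-\xi'}^{2}}\phi(t)\big)(x+2bt\xi)\big| .
\end{gather}
On $\Xi$ we have
$a\abs{\xi}^{2}\leq2\delta_{0}/T^{2}+2/T\leq4\delta_{0}/T^{2}$, so that
$\beta\leq8\delta_{0}/s$.

The kernel of $e^{-s\abs{D-\xi'}^{2}}$ is the heat kernel at time $s$ multiplied by
$e^{i\xi'\cdot(x-y)}$. So Plancherel's theorem in $\xi'$ gives
$$
\int\big|\big(e^{-s\abs{D-\xi'}^{2}}\phi(t)\big)(x)\big|^{2}d\xi'
=\Big(\frac{\pi}{2s}\Big)^{n/2}\int g_{s}(x-y)\abs{\phi(t,y)}^{2}dy ,
$$
where $g_{s}(x)=(2\pi s)^{-n/2}e^{-\abs{x}^{2}/(2s)}$. By the choice of $\omega$,
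$$
g_{s}*{\bf 1}_{\omega}\leq{\bf 1}_{\Omega}+\int_{\abs{x}\geq\delta/2}g_{s}
\leq{\bf 1}_{\Omega}+2^{n/2}e^{-32\delta_{0}/s}.
$$
Using (\ref{eqGal}), $d\xi\leq d\xi'$ and $\norm{\phi(t)}\leq1$, we deduce that
\begin{gather}\label{eqA}
\int_{\Xi}A_{\xi}\,d\xi\leq Cs^{-n/2}
\big(e^{16\delta_{0}/s}\,\O+e^{-16\delta_{0}/s}\big).
\end{gather}

Integrate the inequality of lem.\ref{lem:frame} over $\Xi$. H\"older's inequality,
(\ref{eqPl}) and (\ref{eqA}) yield
$$
1\leq Cc^{-n/2}e^{C/T}
\big(e^{16\theta\delta_{0}/(cT)}\,\O^{\theta}+e^{-16\theta\delta_{0}/(cT)}\big),
$$
where $C$ and $\theta$ do not depend on $c$. Fix $c$ so that
$16\theta\delta_{0}/c\geq C+1$. For small $T$, the last term then contributes at
most $1/2$, and the lemma follows.
\end{proof}

\subsection{Proof of th.\ref{th:z}.}\label{sec:z}

We first prove that i) implies iii) on $\R^{n}$. The frequencies left out by
lem.\ref{lem:low} are damped, so we can use the Lebeau--Robbiano iteration
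\cite{LR95}, in the form given in \cite{Mil10}.

Let $T\leq T_{0}$, $\eps\in]0,1/2]$ and $\phi(t)=e^{zt\Delta}f$. For $t\geq T/2$,
the part of $\phi(t)$ with frequencies in
$\set{a\abs{\eta}^{2}>\delta_{0}/(\eps T)^{2}}$ has squared norm at most
$e^{-\delta_{0}/(\eps^{2}T)}\norm{f}^{2}$. Apply lem.\ref{lem:low} to the other
part on $[T-\eps T,T]$. With $F(T)=\frac{1}{2}e^{-C_{*}/(\eps T)}$, this gives
$$
F(T)\norm{\phi(T)}^{2}\leq\int_{0}^{T}\norm{\phi(t)}_{\Omega}^{2}dt
+\tfrac{3}{2}e^{-\delta_{0}/(\eps^{2}T)}\norm{\phi(0)}^{2}.
$$
Fix $\eps$ so that $\delta_{0}/\eps^{2}\geq2C_{*}/\eps+2$. The last coefficient is
then at most $F(T/2)$. On the interval $[T_{k+1},T_{k}]$, where $T_{k}=2^{1-k}T$ and
$k\geq1$, the inequality becomes
$$
F(T_{k+1})\norm{\phi(T_{k})}^{2}-F(T_{k+2})\norm{\phi(T_{k+1})}^{2}
\leq\int_{T_{k+1}}^{T_{k}}\norm{\phi(t)}_{\Omega}^{2}dt .
$$
Summing over $k$ proves (\ref{eqobs}) with $\alpha=0$ and constant $Ce^{C/T}$. The
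case $T>T_{0}$ follows, because the cost is non-increasing in $T$.

For a general product $M$, let $f\in C^{\infty}_{0}(M)$. Lift to the universal cover
and perform odd reflections across the faces. The solution extends to a solution
$\tilde{\phi}$ on $\R^{n}$, which is periodic in the variables $x'\in\R^{q}$ of the
bounded factors. The images of $\Omega$ form a set satisfying i) with the same $R$
and $\delta$. If $q=0$, we are done. Otherwise, let
$\chi\in C^{\infty}_{0}(\R^{q})$ be non-zero. By Duhamel's formula, the solution
with initial value $\chi(x'/k)\tilde{\phi}(0)$ differs from
$\chi(x'/k)\tilde{\phi}(t)$ by $O(k^{q/2-1})$ in $L^{2}(\R^{n})$, uniformly on
$[0,T]$. Apply the inequality on $\R^{n}$ to this solution, divide by $k^{q/2}$ and
let $k\to\infty$. We obtain the inequality on $M$ with the same constant.

It is clear that iii) implies ii). Finally, assume that i) fails. Then a fixed
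non-zero test function has translates $f_{k}\in C^{\infty}_{0}(M)$ whose supports
are at distances $d_{k}\to\infty$ from $\Omega$. Let $\phi_{k}=e^{zt\Delta}f_{k}$
and $\chi_{k}=(1-d(\cdot,\Omega)/d_{k})_{+}$. Integration by parts gives
$\frac{d}{dt}\int\chi_{k}\abs{\phi_{k}}^{2}
\leq2d_{k}^{-1}\norm{f_{k}}\norm{\nabla f_{k}}$. Hence
$\norm{\phi_{k}}_{]0,T[\times\Omega}\to0$. By the spectral theorem and Jensen's
inequality,
$\norm{\phi_{k}(T)}\geq\norm{f_{k}}\exp(-T\norm{\nabla f_{k}}^{2}/\norm{f_{k}}^{2})$,
and this bound does not depend on $k$. So ii) fails.

\subsection{Proof of th.\ref{th:meas}.}

Write $\O_{T}(f)=\norm{e^{it\Delta}f}_{]0,T[\times\Omega}$. By duality, ii) is
equivalent to the inequality $\norm{f}_{H^{-N}}\leq C\O_{T}(f)$ for Schwartz
functions $f$. If $\Omega$ is not thick, there are points $y_{k}$ with
$\abs{\Omega\cap B(y_{k},k)}\to0$. As in \cite{MPS21}, Gaussians centered at $y_{k}$
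then violate this inequality.

Conversely, let $\Omega$ be thick. It suffices to prove the inequality in time $2T$
for every $T\leq1$. Let $m_{f}(\xi)=\norm{\hat{f}}_{B(\xi,1)}$. We apply
lem.\ref{lem:frame} with $\omega=\Omega$, $z=i$ and $s=0$. Since
$\abs{G_{\xi}(it)(x)}=\abs{(e^{it\Delta}f)(x+2t\xi)}$, it gives, for all $f$ and
$\xi$,
\begin{gather}\label{eqm}
m_{f}(\xi)\leq C\,\O_{T}(f)^{\theta}\norm{f}^{1-\theta},
\end{gather}
where constants may now depend on $T$.

Let $N_{0}=n/(2\theta)$ and $\jap{\xi}=(1+\abs{\xi}^{2})^{1/2}$. Given $f\neq0$,
choose $\xi$ maximizing $\jap{\xi}^{-N_{0}}m_{f}(\xi)$. Fix a non-negative
$\chi\in C^{\infty}_{0}(]0,T/4[)$ with integral $1$, and let
$$
g=\int\chi(t)\,e^{it\Delta/\jap{\xi}^{2}}f\,dt .
$$
Then $\O_{T}(g)\leq\O_{2T}(f)$. The multiplier taking $\hat{f}$ to $\hat{g}$ has
modulus at least $1/2$ on $B(\xi,1)$, and decays faster than any power of
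$\jap{\eta}/\jap{\xi}$. Hence $m_{g}(\xi)\geq m_{f}(\xi)/2$ and, by the choice
of $\xi$,
$$
\norm{g}^{2}\leq C\int\Big(1+\frac{\jap{\eta}}{\jap{\xi}}\Big)^{-2N_{0}-n-1}
m_{f}(\eta)^{2}\,d\eta\leq C\jap{\xi}^{n}m_{f}(\xi)^{2}.
$$
Applying (\ref{eqm}) to $g$ now yields
$\jap{\xi}^{-N_{0}}m_{f}(\xi)\leq C\O_{2T}(f)$. Since $\xi$ is a maximum point, we
conclude that $\norm{f}_{H^{-N_{0}-n}}\leq C\O_{2T}(f)$.

\end{document}
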